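\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathtools,enumerate,geometry,hyperref}

\theoremstyle{plain}
\newtheorem*{MT}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\linspan}{span}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\ed}{\,\mathrm d}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\BB}{\mathcal B}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\KK}{\mathcal K}
\newcommand{\NN}{\mathcal N}
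\newcommand{\TT}{\mathcal T}
\newcommand{\VV}{\mathcal V}
\newcommand{\jt}{\langle t\rangle}

\begin{document}

\title[Approximate controllability by almost every actuator]{Approximate controllability for Euler and Navier--Stokes equations in the torus by almost every actuator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Almost every single smooth force, with its amplitude as the only control, makes the $\mathrm{2D}$ Euler and Navier--Stokes systems in the torus approximately controllable in any time, subject only to the momentum balance. The same holds for an open and dense set of pairs of forces and, in $\mathrm{3D}$, for a nonempty open set of triples. The actuators need not form a saturating set, and they do not depend on the viscosity.
\end{abstract}

\maketitle

\section{Introduction}
We study the controlled incompressible system in $(0,T)\times\T^d$, where $\T^d=\R^d/2\pi\Z^d$ and $d\in\{2,3\}$,
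\begin{equation}\label{sys-flat}
\p_tu+(u\cdot\nabla)u-\nu\Delta u+\nabla p=h+\sum_{i=1}^n\eta_i(t)f_i,\qquad \diver u=0,\qquad u(0)=u_0.
\end{equation}
Here $u$ is the velocity, $p$ is the pressure, and $h$ is a given force. The viscosity satisfies $\nu\ge0$, so the Euler system is included. The vector fields $f_i$ are the \emph{actuators}, and the scalar functions $\eta_i$ are the controls.

Since the work of Agrachev and Sarychev it has been known that a few well chosen actuators steer~\eqref{sys-flat} close to any target. The proofs rely on exact algebraic relations among the actuators, which an arbitrarily small perturbation destroys. We ask whether controllability itself is so exceptional, and we show that it is not.

\subsection{The evolutionary system}
Let $\VV$ be the Fr\'echet space of smooth, real, divergence free vector fields on $\T^d$. We write $[u]\in\R^d$ for the mean of $u$, $\widehat u(k)$ for its Fourier coefficients, and $\VV_0\coloneqq\{u\in\VV\mid [u]=0\}$. The scalar product of $H^s$, for an integer $s$, is $(u,v)_s=\sum_{|\alpha|\le s}(\p^\alpha u,\p^\alpha v)_{L^2}$, and the norm is $|u|_s$. A set is bounded in $\VV$ if it is bounded in every $H^s$. Such a set is relatively compact in $\VV$. With $\Pi$ the Leray projection, we put
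\[
B(u,v)\coloneqq\Pi((u\cdot\nabla)v),\qquad B(u)\coloneqq B(u,u),\qquad \BB(u,v)\coloneqq B(u,v)+B(v,u).
\]
These fields have zero mean. If $E\coloneqq\linspan\{f_1,\dots,f_n\}\subset\VV$, then~\eqref{sys-flat} becomes
\begin{equation}\label{sys}
\dot u-\nu\Delta u+B(u)=h+\eta,\qquad u(0)=u_0,\qquad \eta(t)\in E.
\end{equation}
Throughout, $h$ is a measurable, locally bounded function of time with values in $\VV_0$. Controls are bounded and measurable, and solutions are locally Lipschitz in time with values in every $H^s$. Integrating~\eqref{sys} over $\T^d$ gives the momentum balance
\begin{equation}\label{momentum}
[u(t)-u_0]\in[E]\coloneqq\{[\phi]\mid\phi\in E\}.
\end{equation}

We use two classical facts, which follow from the $H^s$ energy method (see~\cite[Chapter~3]{MB}).
\begin{enumerate}[(F1)]
\item For $u_0\in\VV$ there is a unique local solution, and it continues as long as $|u|_3$ is bounded. If $d=2$ it is global, and the unforced Euler flow preserves the $L^p$ norms of $\curl u$.
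\item Let $s\ge3$ and let $\bar u$ be a solution on $[0,T]$ with right-hand side $\bar F$. If the number $\vartheta\coloneqq|u_0-\bar u(0)|_s+\int_0^T|F-\bar F|_s\ed t$ is small, then the solution $u$ with data $(u_0,F)$ exists on $[0,T]$ and $|u-\bar u|_s\le C\vartheta$. The threshold and $C$ depend only on $s$ and on upper bounds for $T$ and $\int_0^T|\bar u|_{s+1}\ed t$.
\end{enumerate}
We also use three symmetries. Let $u$ be a solution with viscosity $\nu$ and right-hand side $F$.
\begin{itemize}
\item \emph{Scaling.} For $\alpha>0$, $\alpha u(\alpha t)$ is a solution with viscosity $\alpha\nu$ and right-hand side $\alpha^2F(\alpha t)$.
\item \emph{Galilean invariance.} For $c\in\R^d$, $u(t,x+tc)-c$ is a solution with right-hand side $F(t,x+tc)$.
\item \emph{Time reversal.} If $\nu=0$, then $-u(-t)$ is a solution with right-hand side $F(-t)$.
\end{itemize}

\subsection{Saturating sets and approximate controllability}

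\begin{definition}
A finite-dimensional space $E\subset\VV$ is \emph{controlling} if the following holds for every $\nu\ge0$ and every $h$. Given $T>0$, $s\ge0$, $\delta>0$, and $u_0,u_1\in\VV$ with $[u_1-u_0]\in[E]$, there is $\eta\in L^\infty((0,T),E)$ such that the solution of~\eqref{sys} exists on $[0,T]$ and $|u(T)-u_1|_s<\delta$.
\end{definition}

By~\eqref{momentum}, the restriction on the means cannot be dropped. It is void if $[E]=\R^d$, and any two states in $\VV_0$ satisfy it.

\begin{definition}[cf.~\cite{AS06,Shi06}]
For a finite-dimensional space $E\subset\VV$, let $\FF(E)$ be the largest linear subspace contained in the convex cone
\[
\Bigl\{\xi-\sum_{j=1}^JB(\zeta_j)\Bigm| J\ge0,\ \xi,\zeta_1,\dots,\zeta_J\in E\Bigr\}.
\]
The space $E$ is \emph{saturating} if the closure in $\VV$ of $\bigcup_j\FF^j(E)$ contains $\VV_0$.
\end{definition}

Saturating spaces are controlling (see Lemma~\ref{L:sat}), but they are rare. Fast oscillations along $\zeta$ produce the force $-B(\zeta)$ and never its opposite. If the fields $f_i$ and $\BB(f_i,f_j)$, $i\le j$, are linearly independent, as they typically are, then the cone above is pointed modulo $E$. Hence $\FF(E)=E$, and the recursion does not start. A one-dimensional space is never saturating.

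Let $\KK(E)$ be the set of $k\in\Z^d\setminus\{0\}$ such that $\widehat\phi(k)\ne0$ for some $\phi\in E$. For $d=2$ we consider the condition
\begin{equation}\label{K}
\KK(E)\text{ generates the group }\Z^2\text{ and contains two vectors of different lengths.}\tag{K}
\end{equation}

\begin{MT}\leavevmode
\begin{enumerate}[\rm(i)]
\item Let $d=2$ and let $g\in\VV_0$ be arbitrary. For almost every $m\in\R^2$, the one-dimensional space $E=\R(m+g)$ is controlling if, and only if, it satisfies~\eqref{K}.
\item Let $d=2$ and $n\ge2$. The $n$-tuples that span a controlling space contain an open and dense subset of $\VV^n$.
\item Let $d=3$ and $n\ge3$. The $n$-tuples that span a controlling space contain a nonempty open subset of $\VV^n$.
\end{enumerate}
\end{MT}

Condition~\eqref{K} holds as soon as the coefficients of $g$ at $(1,0)$, $(0,1)$, and $(1,1)$ are nonzero. Thus, by~(i), the controlling actuators are prevalent in the sense of~\cite{HSY}. For instance, a smooth random field in $\VV$ whose real Fourier coordinates are independent and have densities is almost surely controlling (see Remark~\ref{R:Borel}). By~(ii) and~(iii), controllability can survive every sufficiently small error in the shape of the actuators.

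In Theorem~\ref{T:every} we also treat actuators that are prescribed, not generic. One consequence is that every bump force of small support, nonzero mean, and Diophantine direction controls the $\mathrm{2D}$ Euler system in large time, for almost every initial momentum.

\subsection{Motivation and further references}
Control by low modes was introduced in~\cite{AS05,AS06} and carried over to $\mathrm{3D}$ in~\cite{Shi06,Nersisyan,Ner15}; see also~\cite{GHM}. Condition~\eqref{K} is known for spaces spanned by Fourier modes~\cite{AS06,HM}. Our starting point is the paper of Phan and Rodrigues~\cite{PR}. They replace $\FF$ by a linear recursion that is easier to compute, at the price of adding the fields $\BB(f_i,f_j)$ to the actuators, and they find a saturating set in $\mathrm{3D}$ rectangles. They close by asking for more realistic actuators than eigenfunctions. The proof by a linear test in~\cite{Ner21} also assumes an algebraic saturation property. For generic $\mathrm{2D}$ domains see~\cite{AS08}, where the actuators are tied to the domain, and for the Euler system in bounded domains see~\cite{Rod24}.

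Agrachev's problem of localized actuators~\cite{Agr} was approached in~\cite{NR} and has recently been solved in the torus in~\cite{Loc}, by constructing a locally saturating space. For the recent progress on no-slip walls see~\cite{Wall1,Wall2,HLZZ}. The scalar control of~\cite{HLZZ} is a function of both time and space, whereas in~(i) it is a function of time alone.

The finite-dimensional results just listed all use specially chosen actuators. We know of no earlier global controllability theorem for these equations that covers almost every actuator, or an open set of actuators. For ordinary differential equations, genericity theorems go back to Lobry~\cite{Lob}. In Galerkin approximations of the Euler system the one-sided directions can be handled by Poincar\'e recurrence, a tool that is not available for the full equations.

We use the momentum of the fluid in its place. An actuator with nonzero mean accelerates the whole fluid. A very fast fluid sees the actuator as a moving force, and its Fourier components can then be excited separately. The difficulty is to reach high speed and to come back. We show that the speed can be raised from a fixed value to any larger value in a fixed time, while the remaining part of the velocity ends in a fixed compact set (Lemmas~\ref{L:unif} and~\ref{L:ascent}). To start this process, the mean must first dominate the rest of the velocity. We obtain this from an averaging argument in $m$, which needs no information on the long-time behavior of Euler flows (Theorem~\ref{T:random}). Time reversal provides the way back.

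Several ingredients are borrowed. The excursion from rest to rest and its scaling are Coron's return method~\cite{Cor,CF}, and uniform flows play this role in~\cite{NR}. The averaging of a force by a large mean velocity is used in~\cite{CZ,CMTZ}. The proof of Lemma~\ref{L:unif} is a modified energy argument in the spirit of~\cite{HITW}.

\medskip
Section~\ref{S:App} shows that a space is controlling if it contains a \emph{launching} actuator and its Fourier components are saturating. Section~\ref{S:Launch} produces launching actuators and proves the Main Theorem. Section~\ref{S:Final} lists what remains open.

\section{Approximate controllability}\label{S:App}
A vector $m\in\R^d$ is \emph{Diophantine} if there are $c,N>0$ such that $|k\cdot m|\ge c|k|^{-N}$ for all $k\in\Z^d\setminus\{0\}$. Almost every vector is Diophantine. We let $|\cdot|_*$ be the norm of $W^{1,6}$ if $d=2$, and the norm of $H^3$ if $d=3$.

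\begin{definition}\label{D:launch}
Let $f=m+g$, with $m$ Diophantine and $g\in\VV_0$. We say that $f$ \emph{launches} $u_0\in\VV$ if, for each $\delta>0$, some solution of the Euler system
\[
\dot u+B(u)=\eta(t)f,\qquad u(0)=u_0,
\]
with a bounded scalar control $\eta$, reaches a state $Vm+w$ with $V>0$ and $|w|_*<\delta V$. The actuator $f$ is \emph{launching} if both $f$ and $-f$ launch the state $0$.
\end{definition}

The space of Fourier components of $E$ is
\[
E^\sharp\coloneqq\linspan\{\re(a\,\widehat\phi(k)\mathrm e^{\mathrm ik\cdot x})\mid \phi\in E,\ k\in\Z^d,\ a\in\mathbb C\}.
\]
It contains $[E]$, and it is usually infinite-dimensional.

\begin{theorem}\label{T:App}
Let $d\in\{2,3\}$. If $E$ contains a launching actuator and $E^\sharp$ contains a saturating space, then $E$ is controlling.
\end{theorem}

The proof is given in Section~\ref{sS:proofApp}, after some preparation.

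\subsection{Control at high speed}
Let $\TT(E)$ be the set of $\xi\in\VV$ with the following property: for all $\nu$, $h$, $s$, and $u_0\in\VV$, controls in $E$ steer $u_0$ arbitrarily close to $u_0+\xi$ in $H^s$, in arbitrarily short time. The next lemma is the usual saturation argument~\cite{AS06,Shi06,GHM}. We include the proof because we need it for all $\nu\ge0$ and all $s$.

\begin{lemma}\label{L:sat}
We have $E\subset\TT(E)$. If $\VV_0\subset\TT(E)$, then $E$ is controlling. Every saturating space is controlling.
\end{lemma}

\begin{proof}
Let $s\ge3$. By its definition, $\TT(E)$ is closed and stable under addition. For $\xi\in E$, apply the control $\xi/\theta$ on $(0,\theta)$ and compare with $u_0+t\xi/\theta$. By~(F2), the error is $O(\theta)$. Hence $E\subset\TT(E)$.

Suppose that $\VV_0\subset\TT(E)$. Then $E+\VV_0\subset\TT(E)$, so an admissible target $u_1$ can be approached in arbitrarily short time, from any initial time. Given $\delta$, by~(F2) there are $\delta',\theta>0$ such that an uncontrolled solution that is $\delta'$-close to $u_1$ at a time in $[0,T]$ stays $\delta$-close for a further time $\theta$. We alternate between steering into the $\delta'$-ball and waiting for time $\theta$. After finitely many steps we arrive at time $T$ inside the $\delta$-ball. Thus $E$ is controlling.

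Finally, let $\R\zeta\subset\TT(E)$. On $[0,\Lambda^{-2}]$, the path $\bar u=u_0+\Lambda\zeta-t\Lambda^2B(\zeta)$ solves the uncontrolled equation up to an error $O(\Lambda)$, and $\int|\bar u|_{s+1}\ed t=O(\Lambda^{-1})$. So we may translate by $\Lambda\zeta$, wait for time $\Lambda^{-2}$, and translate by $-\Lambda\zeta$. By~(F2), the result is $u_0-B(\zeta)+O(\Lambda^{-1})$. Hence $-B(\zeta)\in\TT(E)$, and by induction $\FF^j(E)\subset\TT(E)$ for all $j$.
\end{proof}

\begin{lemma}\label{L:high}
Suppose that $E^\sharp$ contains a saturating space and that $m$ is Diophantine. Fix $\nu$, $h$, $s$, and $\delta>0$. Let $V_j\to\infty$, and let $(p_j^-)$ and $(p_j^+)$ be bounded sequences in $\VV$ with $[p_j^+-p_j^-]\in[E]$. Then, for some $j$, a control in $E$ steers $V_jm+p_j^-$ in time $1$ to within $\delta$ of $V_jm+p_j^+$ in $H^s$.
\end{lemma}

\begin{proof}
We may assume that $s\ge3$ and, passing to a subsequence, that $p_j^\pm\to p^\pm$ in $\VV$ and $V_jm\to\theta$ in $\T^d$. There is a saturating space $E'$ with $[E]\subset E'\subset E^\sharp$. By Lemma~\ref{L:sat}, there is a solution $v$ with viscosity $\nu$ and right-hand side $\xi\in L^\infty((0,1),E')$ such that
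\[
v(0)=p^-,\qquad |v(1)-p^+(\cdot+\theta)|_s<\delta/2.
\]
Write $\xi$ as a finite sum $\sum_l\re(a_l(t)\widehat\phi_l(k_l)\mathrm e^{\mathrm ik_l\cdot x})$, with $\phi_l\in E$ and $a_l$ bounded, and choose the control
\[
\eta_j(t)\coloneqq\sum_l\re\bigl(a_l(t)\mathrm e^{-\mathrm iV_jt\,k_l\cdot m}\bigr)\phi_l\in E.
\]
If $u_j$ is the corresponding solution, then $v_j(t,x)\coloneqq u_j(t,x+V_jtm)-V_jm$ starts at $p_j^-$ and has right-hand side $F_j(t,x)\coloneqq(h+\eta_j)(t,x+V_jtm)$.

Each Fourier coefficient of $F_j-\xi$ is a finite sum of terms $b(t)\mathrm e^{\mathrm iV_jt\,k\cdot m}$, where $b$ is bounded and independent of $j$, and $k\ne0$. Here we use $[h]=0$. Since $k\cdot m\ne0$, the Riemann--Lebesgue lemma shows that each Fourier coefficient of $P_j(t)\coloneqq\int_0^t(F_j-\xi)\ed t'$ tends to zero, uniformly on $[0,1]$. As $P_j$ is bounded in $\VV$, it tends to zero in $C([0,1],H^k)$ for every $k$.

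Now $v+P_j$ is a solution with right-hand side $F_j+\BB(v,P_j)+B(P_j)-\nu\Delta P_j$. By~(F2), $v_j$ exists on $[0,1]$ for large $j$, and $v_j(1)\to v(1)$ in $H^s$. Therefore $u_j(1)-V_jm\to v(1,\cdot-\theta)$, which is within $\delta/2$ of $p^+$.
\end{proof}

\subsection{Changing the speed}\label{sS:speed}
Fix $f=m+g$, with $m$ Diophantine and $g\in\VV_0$. The operator $D\coloneqq m\cdot\nabla$ is invertible on $\VV_0$, with a fixed loss of derivatives. Let $\chi\colon\R\to[0,1]$ be smooth and even, equal to $1$ on $[-\frac14,\frac14]$ and to $0$ outside $(-\frac12,\frac12)$. For $\lambda\ge1$ and $\tau\in(0,1]$ we define
\[
V(t)\coloneqq\lambda\Bigl(1+\chi(t)\bigl(t^2(1-\chi(t/\tau))+\tau^2\bigr)^{-2}\Bigr),\qquad \jt\coloneqq|t|+\tau.
\]
This function is even. It equals $\lambda$ for $|t|\ge\frac12$, and it equals
\[
V_\tau\coloneqq\lambda(1+\tau^{-4})
\]
near $t=0$. On $[-1,1]$ we have $V\ge c\lambda\jt^{-4}$ and $|V^{(j)}|\le C_j\lambda\jt^{-4-j}$, uniformly in $\tau$. For $\nu\in[0,1]$ we set
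\begin{equation}\label{defz}
\begin{aligned}
z_1&\coloneqq(\dot V/V)D^{-1}g,&y&\coloneqq-V^{-1}D^{-1}\bigl(\dot z_1+B(z_1)-\nu\Delta z_1\bigr),\\
z&\coloneqq z_1+y,&R&\coloneqq\dot y+\BB(z_1,y)+B(y)-\nu\Delta y,\\
\zeta&\coloneqq V^{-1}D^{-1}z_1.
\end{aligned}
\end{equation}
These fields belong to $\VV_0$. They vanish near $t=0$ and for $|t|\ge\frac12$. For every $k$,
\begin{equation}\label{bounds}
|z_1|_k\le\frac{C_k}{\jt},\qquad |y|_k+|\zeta|_k\le\frac{C_k\jt^2}{\lambda},\qquad |\dot\zeta|_k+|R|_k\le\frac{C_k}{\lambda},
\end{equation}
where $C_k$ depends only on $k$, on $m$, and on an upper bound for one Sobolev norm of $g$. Further, $y$ and $R$ are polynomials in $\nu$ of degree at most two, and their coefficients obey the same bounds.

Since $VDz_1=\dot Vg$, the field $Vm+z$ is a solution with right-hand side $\dot Vf+R$. Consequently $u=Vm+z+r$ is a solution with right-hand side $\dot Vf+F$ if, and only if,
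\begin{equation}\label{eqr}
\NN_\nu(r)\coloneqq\dot r+VDr+\BB(z,r)+B(r)-\nu\Delta r+R=F.
\end{equation}
The integral of $|z|_k$ is in general of order $\log(1/\tau)$, so the usual energy estimate for~\eqref{eqr} is not uniform in $\tau$. The next lemma removes this loss.

\begin{lemma}\label{L:unif}
Let $s\ge3$, and let $r,a,b,F$ take values in $\VV$ and satisfy
\begin{equation}\label{lin}
\dot r+VDr+B(z+a,r)+B(r,z+b)-\nu\Delta r=F
\end{equation}
on $[t_0,t_1]$. Then
\begin{equation}\label{unif}
|r(t_1)|_s\le C\Bigl(|r(t_0)|_s+\int_{t_0}^{t_1}|F|_s\ed t\Bigr)\exp\Bigl(C\int_{t_0}^{t_1}(1+M)\ed t\Bigr),
\end{equation}
where $M=|a|_s+|b|_{s+1}$. If $a=r$ and $b=0$, we may take $M=|r|_{C^1}$. If $\nu=0$, the estimate also holds with $r(t_0)$ and $r(t_1)$ exchanged. The constant $C$ depends only on $s$ and on finitely many of the constants in~\eqref{bounds}. In particular, it does not depend on $\tau$, $\lambda$, or $\nu\in[0,1]$.
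\end{lemma}

The proof is in Section~\ref{ssS:unif}. On time intervals of bounded length, the lemma has two consequences, both uniform in $\tau$, $\lambda$, and $\nu$.
\begin{enumerate}[(U1)]
\item Statement~(F2) holds for equation~\eqref{eqr}. Indeed, if $\NN_\nu(\bar r)=\bar F$ and $\NN_\nu(r)=F$, then $r-\bar r$ solves~\eqref{lin} with $a=r$, $b=\bar r$, and right-hand side $F-\bar F$. We conclude by~\eqref{unif} and a continuity argument.
\item If $F$ and the initial value are bounded in $\VV$, then a solution of~\eqref{eqr} that is bounded in $H^3$ is bounded in $\VV$. This is the case $a=r$, $b=0$.
\end{enumerate}

\begin{lemma}\label{L:ascent}
There are $\lambda_0\ge1$ and $\kappa>0$, depending only on $m$ and on an upper bound for one Sobolev norm of $g$, with the following property. If $\lambda\ge\lambda_0$, $w\in\VV$, and $|w|_*\le\kappa$, then the solution of
\[
\NN_0(r)=0,\qquad r(-1)=w,
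\]
exists on $[-1,0]$ and is bounded in $\VV$, uniformly in $\tau$.
\end{lemma}

The proof is in Section~\ref{ssS:ascent}. We now fix one $\lambda$ that is admissible in Lemma~\ref{L:ascent} for both $f$ and $-f$.

\begin{lemma}\label{L:ref}\leavevmode
\begin{enumerate}[\rm(a)]
\item If $f$ launches $u_0$, there are $\alpha>0$, $T_->1$, and $\eta_-\in L^\infty((-T_-,0),\R f)$, independent of $\tau$, such that the solution of
\[
\NN_0(\bar r^-)=\eta_-,\qquad \lambda m+\bar r^-(-T_-)=\alpha u_0,
\]
exists on $[-T_-,0]$ and is bounded in $\VV$, uniformly in $\tau$.
\item If $-f$ launches $-u_1$, there are likewise $\alpha'>0$, $T_+>1$, $\eta_+\in L^\infty((0,T_+),\R f)$, and uniformly bounded solutions on $[0,T_+]$ of
\[
\NN_0(\bar r^+)=\eta_+,\qquad \lambda m+\bar r^+(T_+)=\alpha'u_1.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\delta=\kappa/\lambda$ in Definition~\ref{D:launch}, then rescale and shift the time. We obtain an Euler solution $u$ on some interval $[-T_-,-1]$, going from $\alpha u_0$ to $\lambda m+w$, with $|w|_*\le\kappa$. On this interval $V=\lambda$ and $z=R=0$. We put $\bar r^-=u-\lambda m$ there, and we continue it on $[-1,0]$ by Lemma~\ref{L:ascent}, with $\eta_-=0$. This proves~(a).

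For~(b), apply~(a) to $-f$ and $-u_1$. This gives an Euler solution $-Vm+\tilde z+\tilde r$ with control $-\dot Vf+\tilde\eta$. By~\eqref{defz} we have $\tilde z=z_1-y$. For $\nu=0$ the function $z_1$ is odd in $t$ and $y$ is even, so $-\tilde z(-t)=z(t)$. By time reversal, $Vm+z-\tilde r(-t)$ is then an Euler solution with control $\dot Vf+\tilde\eta(-t)$. We take $\bar r^+(t)=-\tilde r(-t)$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:App}}\label{sS:proofApp}
Let $f\in E$ be launching. Fix $\nu\ge0$, $h$, $s\ge3$, and $u_0,u_1\in\VV$ with $[u_0]=[u_1]$. By Lemma~\ref{L:sat}, it suffices to steer $u_0$ arbitrarily close to $u_1$ in arbitrarily short time. Let $\bar r^\pm$ be the solutions given by Lemma~\ref{L:ref} when the initial and final states are both $0$. Their means lie in $\R m$.

We write $O(\e^i)$ for a field bounded by $C_k\e^i$ in every $H^k$, uniformly in $t$ and $\tau$. Rescaling with a small factor $\e$ gives a system with viscosity $\e\nu\le1$ and given force $h^\e=O(\e^2)$. We shall steer this system from $\e u_0$ to within $C\e^2$ of $\e u_1$ in time $T_-+1+T_+$, with $C$ independent of $\e$. In the original variables, this brings $u_0$ to within $C\e$ of $u_1$ in time $\e(T_-+1+T_+)$, as required. In each step below we shift the origin of time as convenient.

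\smallskip\noindent
$\bullet$ Step 1: \emph{Acceleration.}
On $[-T_-,0]$ we apply the control $\dot Vf+\eta_-$. The remainder $r$ solves
\[
\NN_{\e\nu}(r)=\eta_-+h^\e,\qquad r(-T_-)=\bar r^-(-T_-)+\e u_0.
\]
By~\eqref{bounds} and the polynomial dependence on the viscosity, $\NN_{\e\nu}(\bar r^-)=\eta_-+O(\e)$. By~(U1) and~(U2), for $\e$ below a threshold independent of $\tau$, the solution exists and is bounded in $\VV$, uniformly in $\tau$. Since $z(0)=0$, we arrive at a state
\[
V_\tau m+p_\tau^-,\qquad\text{with }(p_\tau^-)_\tau\text{ bounded in }\VV\text{ and }[p_\tau^-]\in\e[u_0]+\R m.
\]

\smallskip\noindent
$\bullet$ Step 2: \emph{Deceleration.}
Let $z^0$ be the value of $z$ at zero viscosity. Let $y'$ and $R'$ be the derivatives of $y$ and $R$ with respect to the viscosity, at zero. On $[0,T_+]$ we solve backwards the inviscid linear problem
\[
\dot r_1+VDr_1+\BB(z^0+\bar r^+,r_1)=\nu\bigl(\Delta\bar r^+-\BB(y',\bar r^+)-R'\bigr),\qquad r_1(T_+)=u_1.
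\]
The right-hand side has zero mean and is $O(1)$. Hence $[r_1]=[u_1]$ and, by Lemma~\ref{L:unif} with $a=b=\bar r^+$, we have $r_1=O(1)$. The equation for $r_1$ cancels the terms of order $\e$ in $\NN_{\e\nu}(\bar r^++\e r_1)$, so that
\[
\NN_{\e\nu}(\bar r^++\e r_1)=\eta_++O(\e^2),\qquad \lambda m+(\bar r^++\e r_1)(T_+)=\e u_1.
\]
Put $p_\tau^+\coloneqq(\bar r^++\e r_1)(0)$. This family is bounded in $\VV$, and $[p_\tau^+]\in\e[u_1]+\R m$. By~(U1), for small $\e$ the control $\dot Vf+\eta_+$ steers every smooth state within $\e^2$ of $V_\tau m+p_\tau^+$ to within $C\e^2$ of $\e u_1$, in $H^s$. Neither $C$ nor the threshold for $\e$ depends on $\tau$.

\smallskip\noindent
$\bullet$ Step 3: \emph{The junction.}
Now fix $\e$ and take a sequence $\tau_j\to0$. The unit time interval between the two previous steps does not depend on $j$, and neither does the force $h^\e$ on it. Moreover, $[p_{\tau_j}^+-p_{\tau_j}^-]\in\R m\subset[E]$. By Lemma~\ref{L:high}, for some $j$ a control in $E$ steers $V_{\tau_j}m+p_{\tau_j}^-$ in time $1$ to within $\e^2$ of $V_{\tau_j}m+p_{\tau_j}^+$. We concatenate the three controls for this value of $\tau$.\qed

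\subsubsection{Proof of Lemma~\ref{L:unif}}\label{ssS:unif}
For $\xi\in\VV$, let $q(\xi,r)\coloneqq((\xi\cdot\nabla)r+(r\cdot\nabla)\xi,r)_s$. Since $\diver\xi=0$, the terms with $s+1$ derivatives on $r$ integrate to zero. By the Leibniz rule,
\begin{equation}\label{qform}
q(\xi,r)=\sum_{|\beta|,|\gamma|\le s}\int_{\T^d}c_{\beta\gamma}(\xi)\,\p^\beta r\cdot\p^\gamma r\ed x,
\end{equation}
where the entries of the matrices $c_{\beta\gamma}(\xi)$ are linear combinations, with constant coefficients, of derivatives of $\xi$ of order at most $s+1$. The standard product and commutator estimates give, for either choice of $M$,
\begin{equation}\label{en1}
\tfrac12\tfrac{\mathrm d}{\mathrm dt}|r|_s^2+\nu|\nabla r|_s^2=-q(z,r)+I_1,\qquad |I_1|\le CM|r|_s^2+|F|_s|r|_s.
\end{equation}

Let $t_*>0$ be small, to be fixed below. Put $\tilde\zeta\coloneqq\chi(t/t_*)\zeta$ if $\tau\le t_*$, and $\tilde\zeta\coloneqq0$ otherwise. We have $VD\zeta=z_1$, and $\jt\ge t_*/4$ wherever the cutoff differs from $1$. So~\eqref{bounds} gives $|\tilde\zeta|_{C^{s+2}}\le C_0t_*^2$, with $C_0$ independent of $t_*$, and
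\begin{equation}\label{cutoff}
|z-VD\tilde\zeta|_{C^{s+1}}+|\p_t\tilde\zeta|_{C^{s+1}}+|z|_{C^{s+1}}|\tilde\zeta|_{C^{s+2}}\le C(t_*).
\end{equation}

To differentiate $q(\tilde\zeta,r)$, we use the material derivative $\DD\coloneqq\p_t+(Vm+z+a)\cdot\nabla$. Equation~\eqref{lin} reads
\begin{equation}\label{material}
\DD r=\nu\Delta r-(r\cdot\nabla)(z+b)-\nabla p+F,\qquad -\Delta p=\sum_{i,j}\p_i(2z+a+b)_j\,\p_jr_i.
\end{equation}
The second identity gives $|\nabla p|_s\le C(|z|_{C^{s+1}}+M)|r|_s$. The constant field $Vm$ contributes no commutator. Hence, for $|\beta|\le s$,
\[
\DD\p^\beta r=\nu\Delta\p^\beta r+G_\beta,\qquad |G_\beta|_{L^2}\le C(|z|_{C^{s+1}}+M)|r|_s+|F|_s.
\]
Also,
\[
\DD c_{\beta\gamma}(\tilde\zeta)=c_{\beta\gamma}(VD\tilde\zeta)+c_{\beta\gamma}(\p_t\tilde\zeta)+((z+a)\cdot\nabla)c_{\beta\gamma}(\tilde\zeta).
\]
The transporting field is divergence free, so the time derivative of~\eqref{qform} is obtained by applying $\DD$ to the integrand. Integrating the viscous terms by parts once and using~\eqref{cutoff}, we find
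\begin{equation}\label{en2}
\begin{gathered}
\tfrac{\mathrm d}{\mathrm dt}q(\tilde\zeta,r)=q(VD\tilde\zeta,r)+I_2,\\
|I_2|\le C_1t_*^2\,\nu|\nabla r|_s^2+C(t_*)\bigl((1+M)|r|_s^2+|F|_s|r|_s\bigr),
\end{gathered}
\end{equation}
where $C_1$ is independent of $t_*$.

Fix $t_*$ so small that $C_1t_*^2\le1$ and $|q(\tilde\zeta,r)|\le\frac14|r|_s^2$. Then the modified energy $\EE\coloneqq\frac12|r|_s^2+q(\tilde\zeta,r)$ lies between $\frac14|r|_s^2$ and $|r|_s^2$. In the sum of~\eqref{en1} and~\eqref{en2}, the two large terms combine into $-q(z-VD\tilde\zeta,r)$, which is bounded by $C|r|_s^2$ because of~\eqref{cutoff}. Therefore
\[
\dot\EE\le C(1+M)\EE+C|F|_s\EE^{1/2}.
\]
If $\nu=0$, the same bound holds for $-\dot\EE$. Gronwall's lemma completes the proof.\qed

\subsubsection{Proof of Lemma~\ref{L:ascent}}\label{ssS:ascent}
By~(F1) and~(U2), it suffices to bound $|r|_3$ uniformly in $\tau$.

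Let $d=3$. Since $\NN_0(0)=R$, we may apply~(U1) with $\bar r=0$. By~\eqref{bounds}, this gives $|r|_3\le C(\kappa+\lambda^{-1})$ when $\kappa$ and $\lambda^{-1}$ are small.

Let $d=2$. Here $|w|_3$ may be large, and we work with the vorticity $\rho\coloneqq\curl r$. The mean of $r$ is constant, and $N\coloneqq|[r]|+|\rho|_{L^6}$ is equivalent to $|r|_{W^{1,6}}$. In particular $|r|_{L^\infty}\le CN$. With $\DD=\p_t+(Vm+z+r)\cdot\nabla$, we have
\[
\DD\rho=-r\cdot\nabla\curl z-\curl R,\qquad \DD r=-(r\cdot\nabla)z-\nabla p-R.
\]
The pressure is given by~\eqref{material} with $a=r$ and $b=0$, so
\[
|\nabla p|_{L^\infty}\le C|\Delta p|_{L^3}\le C(N\jt^{-1}+N^2).
\]
Put $\varphi\coloneqq\nabla\curl\zeta$ and $\sigma\coloneqq\rho+r\cdot\varphi$. Since $VD\varphi=\nabla\curl z_1$, the term $r\cdot\nabla\curl z_1$ cancels in $\DD\sigma$, and
\[
\DD\sigma=-r\cdot\nabla\curl y-\curl R+(\DD r)\cdot\varphi+r\cdot\bigl(\dot\varphi+((z+r)\cdot\nabla)\varphi\bigr).
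\]
From~\eqref{bounds} we obtain
\[
|\DD\sigma|_{L^\infty}\le C\lambda^{-1}(1+N)^2,\qquad |\sigma-\rho|_{L^\infty}\le C\lambda^{-1}N,\qquad \sigma(-1)=\curl w.
\]
The flow of $\DD$ preserves area. Hence, as long as $N\le1$, we have $N\le C(\kappa+\lambda^{-1})$. If $\kappa$ and $\lambda_0^{-1}$ are small, continuity yields $N\le1$ on $[-1,0]$. The same bounds then give $|\rho|_{L^\infty}\le|\curl w|_{L^\infty}+C$.

The logarithmic inequality of Beale, Kato, and Majda~\cite{BKM,MB} now shows that $|r|_{C^1}\le C_w\log(\mathrm e+|r|_3)$, with $C_w$ independent of $\tau$. Inserting this in~\eqref{unif}, with $M=|r|_{C^1}$, we find
\[
\log(\mathrm e+|r(t)|_3)\le C_w'\Bigl(1+\int_{-1}^t\log(\mathrm e+|r|_3)\ed t'\Bigr).
\]
Gronwall's lemma gives the required bound.\qed

\section{The launching actuators}\label{S:Launch}
We first show that launching is a stable property, and then that it is typical in $\mathrm{2D}$.

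\subsection{Stability}

\begin{theorem}\label{T:open}
Let $d\in\{2,3\}$ and let $m$ be Diophantine. The set of $g\in\VV_0$ for which $m+g$ is launching is open and contains $0$.
\end{theorem}

\begin{proof}
Let $\kappa$ and $\lambda_0$ be as in Lemma~\ref{L:ascent}. They can be chosen constant on a neighborhood of a given $g$. We claim that it suffices to check Definition~\ref{D:launch} for the single value $\delta_0=\kappa/\lambda_0$. Indeed, a state $Vm+w$ with $|w|_*<\delta_0V$ becomes $\lambda_0m+w'$ after scaling, with $|w'|_*<\kappa$. From there, Lemma~\ref{L:ascent} leads to the states $V_\tau m+r(0)$, and $|r(0)|_*/V_\tau\to0$ as $\tau\to0$. This ratio is invariant under scaling, so the claim follows.

The condition for $\delta_0$ is a strict inequality at the end of one smooth trajectory. By~(F2), it persists when we perturb $g$ and keep the same scalar control. The same argument applies to $-f$. Finally, for $g=0$ the fields $\pm tm$ are solutions with a constant control, so $m$ is launching.
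\end{proof}

\subsection{Almost every actuator is launching}

\begin{theorem}\label{T:random}
Let $d=2$ and $g,w_0\in\VV_0$.
\begin{enumerate}[\rm(a)]
\item For almost every $m\in\R^2$, the actuator $m+g$ is launching.
\item For every Diophantine $m$ and almost every $c\in\R^2$, the actuator $m+g$ launches $c+w_0$.
\end{enumerate}
\end{theorem}

\begin{proof}
We start from $c+w_0$, where $c=0$ and $w_0=0$ in case~(a). Let $\xi$ be the parameter that varies, that is, $\xi=m$ in case~(a) and $\xi=c$ in case~(b). We apply $n$ kicks $u\mapsto u+m+g$, and between the kicks $j$ and $j+1$ we let the fluid evolve freely for a time $t_j$. The mean grows like $n$. We shall choose the times so that, on average over $\xi$, the enstrophy grows only like $n$, not like $n^2$.

\smallskip\noindent
$\bullet$ Step 1: \emph{The moving frame.}
Let $\Phi_t$ be the unforced Euler flow on $\VV_0$. Put $X_0=0$ and $X_j\coloneqq\sum_{i\le j}t_i(c+im)$. By Galilean invariance, the state just after the kick $j$ is $c+jm+v_j(\cdot-X_{j-1})$, where
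\begin{equation}\label{rec}
v_1=w_0+g,\qquad v_{j+1}=\Phi_{t_j}(v_j)+g(\cdot+X_j).
\end{equation}
We have $X_j=\theta_j\xi+X_j'$, where $X_j'$ does not depend on $\xi$. Here $\theta_j=\sum_{i\le j}it_i$ in case~(a), and $\theta_j=\sum_{i\le j}t_i$ in case~(b). Given an integer $P\ge2$, we choose the times $t_j>0$, independently of $\xi$, so that
\[
\theta_j=jP^n+P^{n-j},\qquad 1\le j\le n-1.
\]
This is possible because these numbers are positive and increasing.

By~\eqref{rec}, $v_j$ depends on $\xi$ only through the phases $\theta_i\xi\in\T^2$ with $i<j$. In particular, it is a continuous $2\pi\Z^2$-periodic function of $\xi$. Let $\mathbb E$ denote the average over a period. Since $\Phi_t$ preserves the $L^p$ norms of the vorticity, there is $C_0$, depending only on $g$ and $w_0$, such that
\begin{equation}\label{crude}
|\curl v_j|_{L^2}+|\curl v_j|_{L^\infty}\le C_0n,\qquad 1\le j\le n.
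\end{equation}

\smallskip\noindent
$\bullet$ Step 2: \emph{Decorrelation.}
Put $\gamma\coloneqq\curl g$. By~\eqref{rec} and the conservation of enstrophy,
\begin{equation}\label{enstr}
|\curl v_{j+1}|_{L^2}^2=|\curl v_j|_{L^2}^2+|\gamma|_{L^2}^2+2\bigl(\curl\Phi_{t_j}(v_j),\gamma(\cdot+X_j)\bigr)_{L^2}.
\end{equation}
Consider the translations
\[
\xi\mapsto\xi+2\pi P^{-(n-j+1)}a,\qquad a\in\{0,\dots,P-1\}^2,
\]
which preserve $\mathbb E$. For $i<j$ the integer $\theta_i$ is divisible by $P^{n-j+1}$. So these translations leave $v_j$, and hence $\Phi_{t_j}(v_j)$, \emph{exactly} unchanged, however sensitive the flow may be. On the other hand, they move $X_j$ by $2\pi a/P$ modulo $2\pi\Z^2$.

The average over $a$ of $\gamma(\cdot+2\pi a/P)$ is the part $\gamma_P$ of $\gamma$ with frequencies in $P\Z^2$. Using~\eqref{crude}, we obtain
\[
\bigl|\mathbb E\bigl(\curl\Phi_{t_j}(v_j),\gamma(\cdot+X_j)\bigr)_{L^2}\bigr|
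=\bigl|\mathbb E\bigl(\curl\Phi_{t_j}(v_j),\gamma_P(\cdot+X_j)\bigr)_{L^2}\bigr|\le C_0n|\gamma_P|_{L^2}.
\]
As $\gamma$ has zero mean, $\gamma_P\to0$ in $L^2$ when $P\to\infty$. We choose $P=P(n)$ so that the last expression is at most $1$. Summing~\eqref{enstr} gives $\mathbb E|\curl v_n|_{L^2}^2\le Cn$, with $C$ independent of $n$.

\smallskip\noindent
$\bullet$ Step 3: \emph{Conclusion.}
Together with~\eqref{crude}, this gives $\mathbb E|\curl v_n|_{L^6}^6\le Cn^5$, where for each $n$ we use the times chosen for that $n$. By Fatou's lemma,
\[
\liminf_{n\to\infty}n^{-1}|v_n|_{W^{1,6}}=0\qquad\text{for almost every }\xi\in\R^2.
\]
For such a $\xi$, and any $\delta>0$, a suitable finite sequence of kicks reaches a state $nm+w$ with $|w|_*<\delta n$. We replace each kick by a short bounded pulse, as in Lemma~\ref{L:sat}. By~(F2), the strict inequality persists. This proves~(b). It also proves that $m+g$ launches $0$ for almost every $m$. Applying the same result to $-g$ gives~(a).
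\end{proof}

\begin{remark}\label{R:Borel}
For each $\delta$, the condition in Definition~\ref{D:launch} is open in $f$, by~(F2). The Diophantine vectors form a Borel set. Hence the launching actuators form a Borel subset of $\VV$, and Fubini's theorem can be applied to Theorem~\ref{T:random}(a). This justifies the comments that follow the Main Theorem.
\end{remark}

\subsection{Proof of the Main Theorem}
We need the following known facts about Fourier modes.

\begin{lemma}\label{L:modes}\leavevmode
\begin{enumerate}[\rm(a)]
\item Let $d=2$. If $E$ satisfies~\eqref{K}, then $E^\sharp$ contains a saturating space. If it does not, then $E$ is not controlling.
\item Let $d=3$. Suppose that, for each $k$ in the standard basis of $\Z^3$, the vectors $\widehat\phi(k)$, $\phi\in E$, span the complex plane orthogonal to $k$. Then $E^\sharp$ contains a saturating space.
\end{enumerate}
\end{lemma}

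\begin{proof}
Let $H_k\subset\VV_0$ be the space of fields with frequencies $\pm k$.

(a) If $d=2$, then $E^\sharp\supset H_k$ for all $k\in\KK(E)$, and $B$ vanishes on each $H_k$. For $\zeta\in H_k$ and $\zeta'\in H_l$ we thus have $B(\zeta\pm\zeta')=\pm\BB(\zeta,\zeta')$. On the complex fields with vorticities $\mathrm e^{\mathrm ik\cdot x}$ and $\mathrm e^{\mathrm il\cdot x}$, the vorticity of $\BB$ equals, up to sign,
\[
(k_1l_2-k_2l_1)(|k|^{-2}-|l|^{-2})\,\mathrm e^{\mathrm i(k+l)\cdot x}.
\]
Hence $\FF(H_k+H_l)\supset H_{k+l}$ if $k$ and $l$ are not parallel and have different lengths. By~\cite[Proposition~4.4 and Corollary~4.5]{HM}, such additions produce all of $\Z^2\setminus\{0\}$ from any finite symmetric set that generates $\Z^2$ and contains two vectors of different lengths. Under~\eqref{K}, $\KK(E)$ contains such a set.

Suppose that~\eqref{K} fails, and take $h=0$ and $u_0=0$. If $\KK(E)$ lies in a proper subgroup of $\Z^2$, then so do the frequencies of the solution. If $\KK(E)$ lies in a circle centered at the origin, then the constants and the corresponding eigenspace of $\Delta$ span an invariant space containing $E$. In both cases some targets in $\VV_0$ cannot be approached.

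(b) Here $E^\sharp$ contains $H_k$ for the three basis vectors. By~\cite[Theorem~4.1]{Ner15}, if a finite set $\KK$ generates $\Z^3$, then the iterates under $\FF$ of $\sum_{k\in\KK}H_k$ are dense in $\VV_0$ for every Sobolev norm.
\end{proof}

\noindent\emph{Proof of~{\rm(i)}.} Combine Theorem~\ref{T:random}(a), Lemma~\ref{L:modes}(a), and Theorem~\ref{T:App}.

\smallskip\noindent\emph{Proof of~{\rm(ii)}.} Let $\mathcal O\subset\VV^n$ consist of the tuples with the following three properties: $[f_1]$ and $[f_2]$ are linearly independent; $\widehat f_1(k)\ne0$ for $k=(1,0),(0,1),(1,1)$; and $\linspan\{f_1,f_2\}$ contains a launching actuator. By Lemma~\ref{L:modes}(a) and Theorem~\ref{T:App}, each tuple in $\mathcal O$ spans a controlling space.

The first two properties are open and dense. By Theorem~\ref{T:random}(a), an arbitrarily small change of $[f_1]$ makes $f_1$ launching. So $\mathcal O$ is dense. To see that it is open, let $m+g\in\linspan\{f_1,f_2\}$ be launching. For a nearby tuple, there is a unique combination of the first two fields with the \emph{same} mean $m$. It has the form $m+g'$, with $g'$ close to $g$, and it is launching by Theorem~\ref{T:open}.

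\smallskip\noindent\emph{Proof of~{\rm(iii)}.} Fix a Diophantine $m\in\R^3$. If $(f_1,f_2,f_3)$ is close to the standard basis of constant fields, its span contains a field $m+g$ with $g$ small. By Theorem~\ref{T:open}, this field is launching. The hypothesis of Lemma~\ref{L:modes}(b) holds on an open and dense set of triples. The intersection of these two open sets is nonempty, and Theorem~\ref{T:App} applies to each of its elements. The remaining $n-3$ actuators are arbitrary.\qed

\subsection{Prescribed actuators}
The genericity can be moved from the actuator to the states, at the cost of a large control time.

\begin{theorem}\label{T:every}
Let $d=2$ and $h=0$. Let $E$ be any finite-dimensional space that satisfies~\eqref{K} and contains a field $f$ with Diophantine mean $m$.
\begin{enumerate}[\rm(a)]
\item Let $\nu=0$. For every $w_0\in\VV_0$ and almost every $c\in\R^2$, the states reachable from $c+w_0$ are dense in $\{u\in\VV\mid[u]-c\in[E]\}$.
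\item Let $[E]=\R^2$. For every $u_1\in\VV$, $s\ge0$, and $\delta>0$, there is $\nu_0>0$ such that, for $0<\nu\le\nu_0$, every $u_0\in\VV$ can be steered in some time to within $\delta$ of $u_1$ in $H^s$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $s\ge3$. Suppose that $-f$ launches $-u_1$. We apply Lemma~\ref{L:ref}(b) and~(U1), and we undo the scaling by $\alpha'$. Since $V_\tau$ takes all large values, we obtain a bounded family $(p_W^+)$ in $\VV$, indexed by all large $W$, with $[p_W^+]\in[u_1]+\R m$ and the following property. For each $\delta>0$ there are $\delta',\nu_0>0$, independent of $W$, such that for $0\le\nu\le\nu_0$ every smooth state within $\delta'$ of $Wm+p_W^+$ can be steered to within $\delta$ of $u_1$.

By Lemmas~\ref{L:modes} and~\ref{L:high}, it then suffices to steer $u_0$, for all large $W$, to states $Wm+p_W^-$ with $(p_W^-)$ bounded in $\VV$, provided that $[u_1-u_0]\in[E]$.

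(a) Let $(w_l)$ be a dense sequence in $\VV_0$. By Theorem~\ref{T:random}(b), for almost every $c$ the actuator $f$ launches $c+w_0$, and $-f$ launches $-(c+w_l)$ for every $l$. Lemma~\ref{L:ref}(a), after undoing the scaling by $\alpha$, provides the states $Wm+p_W^-$. So every $c+w_l$ can be approached. The other admissible means are obtained by a final translation in $E\subset\TT(E)$.

(b) By Theorem~\ref{T:random}(b), after an arbitrarily small change of $[u_1]$ we may assume that $-f$ launches $-u_1$. Now let $\nu>0$ and apply the constant control $f$. Then $u(t)=[u_0]+tm+w(t)$, with $w(t)\in\VV_0$. In the frame moving with the mean, $w$ solves the $\mathrm{2D}$ Navier--Stokes system with a force that is bounded in $\VV_0$. The classical dissipative estimates~\cite{Temam} show that $w$ is bounded in $\VV$ for $t\ge0$. We take $p_W^-=[u_0]+w(W)$.
\end{proof}

\begin{example}
Let $\psi$ be any smooth scalar function with $\int\psi\ne0$, supported in a disc of diameter less than $2$. Let $e$ be Diophantine. The localized force $\psi e$ acts as the actuator $f=\Pi(\psi e)$, whose mean is a nonzero multiple of $e$. Its vorticity is nonzero and is supported in the disc, so it is not a trigonometric polynomial. The vorticity is also not invariant under any nontrivial translation, because every nontrivial subgroup of $\T^2$ has an element at distance at least $2\pi/3$ from $0$. Hence $\R f$ satisfies~\eqref{K}, and Theorem~\ref{T:every}(a) applies to the single force $\psi e$. Likewise, Theorem~\ref{T:every}(b) applies to the two forces $(\psi,0)$ and $(0,\psi)$.
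\end{example}

\section{Final Remarks}\label{S:Final}
For almost every actuator in $\mathrm{2D}$, controllability is decided by the Fourier support alone, through the condition~\eqref{K} known for Fourier modes. We do not know whether the exceptional set of means in part~(i) of the Main Theorem can be described explicitly. No such statement can hold for all means if $m+g$ is allowed to be a steady Euler flow: for $\nu=0$ and $h=0$, only multiples of $m+g$ are then reachable from rest. It remains open whether every localized actuator with Diophantine mean controls the Navier--Stokes system at every viscosity. Theorem~\ref{T:every} is a partial answer.

In $\mathrm{3D}$ we obtain an open set, but not a dense one. Theorems~\ref{T:App} and~\ref{T:open} hold in both dimensions. What is missing is Theorem~\ref{T:random}, whose proof uses global regularity and the conservation of enstrophy.

Finally, the method needs an actuator with nonzero mean and uses Galilean invariance. It does not apply to actuators in $\VV_0$, nor to domains with walls, such as the rectangles of~\cite{PR}. It would be interesting to know whether controllability by finitely many actuators is typical in those settings too.

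\end{document}
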